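\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eq}[1]{\begin{equation}#1\end{equation}}
\newcommand{\alg}[1]{\begin{aligned}#1\end{aligned}}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\bfseries\LARGE The threshold between expansion and collapse for the Einstein flow with positive cosmological constant\par}
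\vspace{4mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the fate of all solutions to the vacuum Einstein equations with positive cosmological constant which start near the product of a de Sitter space of dimension at least three with a round sphere, or with a strictly stable Einstein manifold. No symmetry is assumed. Such a solution is either future complete and asymptotically de Sitter, or future incomplete, or it lies on a threshold. On the threshold it is future complete and some observers converge exponentially to the product. The threshold has codimension one: every one-parameter family of data close to a homogeneous model family crosses it exactly once. Near the critical parameter, solutions leave the product after a time given by a universal logarithmic law, and they do so along one of two universal solutions.
\end{abstract}

\section{Introduction}
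A stability theorem for the Einstein flow shows that the basin of an attractor is open. To understand the global dynamics one also has to know the boundary of that basin, and what lies beyond it. In this paper we describe a piece of the boundary of the de Sitter basin for the vacuum equations without symmetry.

\subsection{The positive cosmological constant}
Wald \cite{Wa83} showed that a positive cosmological constant drives most expanding homogeneous models to de Sitter space. Nonlinear stability of de Sitter space is due to Friedrich \cite{Fr86} in four dimensions and to Anderson \cite{An05} in even dimensions. Ringstr\"om \cite{Ri08} proved a spatially localized result in all dimensions $n+1\geq4$; see \cite{Le26} for recent work on the asymptotics. Fajman and Kr\"oncke \cite{FK} proved stability of the solutions generated by compact Einstein metrics in CMC gauge. The cosmic no-hair conjecture, in the form given in \cite{AR16}, asserts that generic future complete solutions are asymptotically de Sitter.

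\subsection{Unstable fixed points and thresholds}
In \cite[Section 3]{FK}, Fajman and Kr\"oncke also study a one-parameter family of homogeneous data on a product of two positive Einstein manifolds. The solutions expand on one side of a critical parameter value and recollapse on the other. At the critical value one factor expands and the other stays fixed. The linear instability of such products is known from \cite{BDM02}, and their homogeneous evolution was studied in \cite{CKP04}. For the related Nariai solution, see the results of Beyer \cite{Be09} in symmetry classes.

This picture resembles the critical phenomena found numerically in gravitational collapse \cite{Ch93,BCS05,GM07}. There one observes a threshold of codimension one, a universal critical solution and a universal scaling law. Rigorous results of this kind are rare; a recent one, in spherical symmetry, is \cite{AKU26}. For products with a compact factor, the global results without symmetry that we know of concern stable backgrounds with $\Lambda=0$ \cite{ABWY,HSW}.

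It is not clear that the homogeneous picture should survive general perturbations. The amplitude of the unstable mode becomes a function on the expanding factor. There are thus infinitely many unstable directions, and different regions leave the critical solution at different times. We show that the threshold nevertheless has codimension one.

\subsection{Main Results}
Let $m,q\geq2$ and $n=m+q$. We set $\Lambda=m(n-1)/2$, so that Einstein's equations read $\ric(g)=mg$. Let $(M^m,g_M)$ and $(K^q,\gamma)$ be closed connected Einstein manifolds with $\ric(g_M)=(m-1)g_M$ and $\ric(\gamma)=m\gamma$. We make the following assumption throughout.
\begin{itemize}
\item[(S)] Either $K$ is a round sphere, or the first positive eigenvalue of $-\Delta_\gamma$ exceeds $2m$ and the Einstein operator $\Delta_E=\na^*\na-2\mathring R$ is positive on transverse traceless tensors.
\end{itemize}
All spherical space forms satisfy (S). The second alternative is strict linear stability in the sense of Perelman's entropy, cf.~\cite{CH15}. Consider the time-symmetric data
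\eq{\label{family}
D_s=\big(e^{2\psi(s)}g_M+e^{2s}\gamma,\,0\big),\qquad (m-1)e^{-2\psi(s)}+qe^{-2s}=n-1 .
}
For $q=m$ this is the family of \cite{FK}, up to scaling and a change of parameter. The development of $D_0$ is the \emph{critical solution}
\eq{\label{crit}
g_*=-dt^2+\cosh^2(t)\,g_M+\gamma .
}
At late times it is locally modelled on
\eq{\label{model}
\bar g=-dt^2+e^{2t}|dx|^2+\gamma\qquad\text{on }\R\times\R^m\times K .
}
The volume of $K$ is unstable, with growth rate
\eq{\label{mu}
\mu=\tfrac12\big(\sqrt{m^2+8m}-m\big)\in(1,2),\qquad \mu^2+m\mu=2m .
}
Two homogeneous solutions $g^\pm$ emanate from $\bar g$ (Lemma \ref{lem:hom}). The first expands in all directions and the second collapses.

\begin{defn}
A future inextendible causal curve is \emph{asymptotically de Sitter} if it eventually stays in a region with the asymptotics of Theorem \ref{thm:ring} below. It is \emph{asymptotically critical} if it eventually stays in a region $\{t\geq t_0,\ |x|\leq3e^{-t}\}\times K$ on which $g-\bar g$ and its first two derivatives decay exponentially in an orthonormal frame of $\bar g$.
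\end{defn}
The square of the Weyl tensor tends to zero in the first case and to a positive constant in the second, so the two cases exclude each other.

\begin{thm}\label{main1}
There are an integer $N_0$ and an $H^{N_0}$-neighbourhood $\mc U$ of $D_0$ in the set of smooth vacuum data on $M\times K$ such that $\mc U$ is the disjoint union of the following three sets.
\begin{itemize}
\item[$\mc E$:] The maximal development is future causally geodesically complete, and every future inextendible causal curve is asymptotically de Sitter.
\item[$\mc T$:] The maximal development is future causally geodesically complete. Every future inextendible causal curve is asymptotically de Sitter or asymptotically critical, and curves of the second kind exist.
\item[$\mc C$:] The maximal development is future causally geodesically incomplete.
\end{itemize}
The sets $\mc E$ and $\mc C$ are open in the $C^\infty$-topology.
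\end{thm}

\begin{thm}\label{main2}
The set $\mc T$ is contained in a Lipschitz graph over a hyperplane complementary to $\dot D_0=\p_sD_s|_{s=0}$. Moreover, there are $s_0,\eps_0>0$ with the following property. Let $D(s)$, $|s|\leq s_0$, be a smooth family of vacuum data with
\eq{\label{close}
\|D(s)-D_s\|_{H^{N_0}}+\|\p_sD(s)-\p_sD_s\|_{H^{N_0}}<\eps_0 .
}
Then there is a unique $s^*\in(-s_0,s_0)$ such that
\[
D(s)\in\mc C\ \text{ for }s<s^*,\qquad D(s^*)\in\mc T,\qquad D(s)\in\mc E\ \text{ for }s>s^* .
\]
For $s\neq s^*$, the development of $D(s)$ contains a timelike curve which starts on the initial hypersurface, along which the metric stays close to the critical one, and which has length
\eq{\label{scaling}
\mu^{-1}\log|s-s^*|^{-1}+O(1).
}
Its end point lies on a spacelike hypersurface whose data converge in $C^2_{\mathrm{loc}}(\R^m\times K)$ to those of a fixed slice of $g^+$ as $s\searrow s^*$, and of $g^-$ as $s\nearrow s^*$.
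\end{thm}

Neither $\mu$ nor $g^\pm$ depends on the family. In particular, near $D_0$ the future complete solutions which violate cosmic no-hair are exactly those on the threshold. They cannot be perturbed away from a family satisfying \eqref{close}, but each such family contains only one of them.

\begin{rem}
There are many families without symmetry. If $M$ is not a round sphere, then $\Delta+m$ is invertible on $M\times K$ by the Lichnerowicz--Obata theorem. One may therefore add an arbitrary small symmetric tensor to the metrics in \eqref{family} and restore the constraint by a conformal change, using the implicit function theorem. For $M=S^m$ this works for tensors invariant under the antipodal map of $S^m$.
\end{rem}

We explain the idea of the proof. Since no perturbative description is valid on a whole slice, we follow each observer separately, on a comoving ball of radius proportional to $e^{-\beta t}$ with
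\eq{\label{beta}
\mu/2<\beta<1 .
}
The choice of this scale is the main point. For $\beta=1$, the scale of the observer's past light cone, null geodesics winding around $K$ are trapped and the top order energy does not decay. For $\beta<1$ it does decay, and derivatives along $\R^m$ decouple. The condition $\beta>\mu/2$ makes all Taylor terms of order at least two in the unstable amplitude decay. Both conditions can be met because $\mu<2$. The only unstable quantities left are the value $a$ and the gradient $p$ of the amplitude at the centre. If $p$ is ever significant, then the amplitude is negative at a neighbouring centre, and that observer collapses. So $p$ plays no role in a complete spacetime, and a single unstable direction remains.

The use of gauge source terms to remove growing gauge modes follows \cite{Ri08,HV18}. The reduction to differential inequalities for unstable, neutral and stable parts is familiar from parabolic blow-up \cite{MZ98}. The incompleteness argument uses rays from a submanifold of higher codimension, as in \cite{GS10}, but needs no curvature condition beyond the field equations. We make no claim about the nature of the singularities in $\mc C$. The Nariai case $m=1$ has additional neutral modes and is not covered.

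\subsection{Overview of the paper}
Section \ref{sec:2} introduces the gauge, analyses the linearized equations and constructs $g^\pm$. In Section \ref{sec:3} we show that the fates of $g^\pm$ persist under local perturbations. Section \ref{sec:4} contains the energy estimates, the analysis of a single observer and the proofs of the main theorems.

\subsection{Notations and Conventions}
Indices $i,j$ refer to $\R^m$, indices $A,B$ to $K$, and $I,J$ to both. Components along $\R\times\R^m$ are taken in the frame $e_0=\p_t$, $e_i=e^{-t}\p_{x^i}$. A tensor on spacetime is thus a collection of tensors on $K$ depending on $(t,x)$. We write $\na=(e_A)$ for the covariant derivative of $\gamma$, $\Delta=-\na^*\na$, a dot for $\p_t$ at fixed $x$, and $\p u=(\dot u,e_iu,\na u)$. For a symmetric tensor $h$ we put $\tau=\sum_ih_{ii}$ and $\kappa=\gamma^{AB}h_{AB}$. If $K$ is a round sphere, $\Pi$ is the $L^2$-projection onto the first spherical harmonics. Otherwise $\Pi=0$. Differential inequalities for nonsmooth quantities refer to upper right derivatives. Standard facts on local existence, Cauchy stability and maximal developments can be found in \cite{Ri09}.

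\section{The Einstein flow near the critical solution}\label{sec:2}

\subsection{Reduced Einstein equations}
Write $g=\bar g+u$. Define one-forms $W$ and $\Upsilon$ by
\eq{\label{gauge}\alg{
&W_0=0,\qquad W_j=-\Pi\na^Au_{jA},\qquad W_A=-\na_A\Pi(\gamma^{BC}u_{BC}),\\
&\Upsilon=\Big(\tr_g(\na^g-\na^{\bar g})-(m-g^{ij}\bar g_{ij})\,\p_t\Big)^\flat-W,
}}
where $\flat$ is taken with respect to $g$. We use the gauge $\Upsilon=0$ and the reduced equation
\eq{\label{reduced}
\ric(g)-mg-\delta^*_g\Upsilon=0,
}
where $\delta^*$ is the symmetrized covariant derivative. Given vacuum data at $t=0$, we put $u_{00}=u_{0I}=0$ there, and determine $\dot u_{00},\dot u_{0I}$ from $\Upsilon=0$. By the constraints and the Bianchi identity, $\Upsilon$ then solves a homogeneous wave equation with zero data. So $\Upsilon=0$ and $g$ is a vacuum metric. From now on, a \emph{solution} satisfies both \eqref{reduced} and $\Upsilon=0$.

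In coordinates $\bar\Gamma^0_{ij}=\bar g_{ij}$ and $\bar\Gamma^i_{0j}=\delta^i_j$. Hence the Euclidean metric of $\R^m$ cancels from \eqref{gauge}, and the equations are invariant under translations in $t$ and affine maps of $x$. In particular, for every small constant symmetric matrix $z$ we have the solution
\[
\bar g+u_z=-dt^2+e^{2t}(\delta_{ij}+z_{ij})dx^idx^j+\gamma .
\]

\subsection{The linearized operator}
The linearization of $\Upsilon$ at $\bar g$ is $\operatorname{div}h-\frac12d\,\tr h+\tau\,dt-W(h)$. That of \eqref{reduced} is
\eq{\label{lin}
Ph+2\delta^*\big(\tau\,dt-W(h)\big)=0,\qquad Ph=\Box_{\bar g}h+2\mathring R_{\bar g}h .
}
The nonzero connection coefficients of the de Sitter factor are given by $\na^{\bar g}_{e_i}e_0=e_i$ and $\na^{\bar g}_{e_i}e_j=\delta_{ij}e_0$. Dividing by $-g^{00}$, we can therefore write \eqref{reduced} as
\eq{\label{wave}
\ddot u+m\dot u-G^I(u)e_I\dot u-G^{IJ}(u)e_Ie_Ju=\mc Lu+Q .
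}
The coefficients $G^I,G^{IJ}$ act as scalars on the components of $u$, with $G^I(0)=0$ and $G^{IJ}(0)=\delta^{IJ}$. The term $Q$ is a smooth function of $u$, $\p u$ and their images under finitely many smoothing operators on $K$, and it vanishes to second order. The linear operator $\mc L$ has coefficients independent of $(t,x)$ and consists of
\begin{itemize}
\item[(a)] terms of order zero, and smoothing operators on $K$ applied to $u$ and $\p u$,
\item[(b)] constant multiples of components of $e_iu$,
\item[(c)] multiples of $\dot\tau$ and $e_I\tau$ in the equations for $u_{00}$ and $u_{0I}$.
\end{itemize}

Now let $h$ be independent of $x$, and put $\mc D=\p_t^2+m\p_t$. The connection coefficients above give
\[
(Ph)_{ij}=(\Delta-\mc D)h_{ij}+2\tau\delta_{ij},\quad (Ph)_{jA}=(\Delta+1-\mc D)h_{jA},\quad (Ph)_{AB}=-(\Delta_E+\mc D)h_{AB},
\]
and $\delta^*(\tau\,dt)_{ij}=-\tau\delta_{ij}$. So the spatial components of \eqref{lin} decouple:
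\eq{\label{spatial}\alg{
\mc Dh_{ij}-\Delta h_{ij}&=0,\\
\mc Dh_{jA}+(\na^*\na-1)h_{jA}-\na_A\Pi\na^Bh_{jB}&=0,\\
\mc Dh_{AB}+\Delta_Eh_{AB}-2\na_A\na_B\Pi\kappa&=0 .
}}
For the other components we use the linearized gauge condition, which reads
\eq{\label{lapse}\alg{
\dot h_{00}+2mh_{00}-2\na^Ah_{0A}&=-\dot\tau-\dot\kappa,\\
\dot h_{0A}+mh_{0A}-\tfrac12\na_Ah_{00}&=\na^Bh_{AB}-\tfrac12\na_A(\tau+\kappa)+\na_A\Pi\kappa,\\
\dot h_{0j}+(m+1)h_{0j}&=(1+\Pi)\na^Ah_{jA}.
}}
We write \eqref{spatial}--\eqref{lapse} as $\dot{\mathbf h}=\mc A\mathbf h$ for
\[
\mathbf h=(h_{IJ},\dot h_{IJ},h_{00},h_{0I})\in\mc H=H^2(K)\times H^1(K)\times H^1(K)\times H^1(K).
\]
With $\langle\cdot\rangle$ denoting the mean over $K$, define
\eq{
\mathsf a(\mathbf h)=\langle\dot\kappa+(m+\mu)\kappa\rangle,\qquad \mathsf z_{ij}(\mathbf h)=\langle h_{ij}+m^{-1}\dot h_{ij}\rangle .
}

\begin{lem}\label{lem:lin}
We have $\mathsf a\circ\mc A=\mu\,\mathsf a$ and $\mathsf z\circ\mc A=0$. There is an invariant splitting $\mc H=\mc H_u\oplus\mc H_0\oplus\mc H_s$, where $\mc H_u$ is an eigenline with eigenvalue $\mu$, $\mc H_0=\{u_z\}$, and $\mc H_s=\ker\mathsf a\cap\ker\mathsf z$. On $\mc H_s$ the semigroup $e^{t\mc A}$ decays exponentially.
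\end{lem}
\begin{proof}
Each line of \eqref{spatial} has the form $\mc Dh+Lh=0$ with $L$ self-adjoint and elliptic. Solutions decay exponentially on the positive spectral subspace of $L$. We determine the rest of the spectrum. For the first line, $L\geq0$ and the kernel consists of the constants.

On divergence free one-forms $X$ we have $((\na^*\na-m)X,X)_{L^2}=2\|\delta^*X\|^2_{L^2}$. If $-\Delta f=\lambda f$, then $\na^*\na\,df=(\lambda-m)df$. By (S), every positive $\lambda$ exceeds $2m$, except for $\lambda_1=qm/(q-1)$ on the sphere. There the term with $\Pi$ changes the eigenvalue of $L$ to $2\lambda_1-m-1>0$. So $L>0$ in the second line.

Symmetric tensors on $K$ are spanned by $f\gamma$, $\na^2f$, $\delta^*X$ with $X$ divergence free, and transverse traceless tensors \cite{Bes}. On the first two types $\Delta_E$ has eigenvalue $\lambda-2m$. On the third, $\Delta_E\delta^*X=\delta^*(\na^*\na-m)X$, so $\Delta_E$ is positive there. It is positive on the fourth by (S), and by direct computation on the sphere. A first spherical harmonic $f$ satisfies $\na^2f=-(\lambda_1/q)f\gamma$, and $L$ has eigenvalue $3\lambda_1-2m>0$ on $f\gamma$. So the only nonpositive eigenvalue in the third line is $-2m$, with eigentensor $\gamma$. It gives the rates $\mu$ and $-m-\mu$. The kernel in the first line gives the rates $0$ and $-m$.

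Finally, for \eqref{lapse} with zero right hand side, the norm $(\|h_{00}\|^2+4\sum_I\|h_{0I}\|^2)^{1/2}$ decays at least like $e^{-mt}$. This holds in $L^2$, and in $H^1$ by commuting with the Hodge Laplacian. The right hand side of \eqref{lapse} is a bounded map of $(h_{IJ},\dot h_{IJ})\in H^2\times H^1$ into $H^1$ which vanishes on $\mc H_0$. The lemma follows from Duhamel's formula.
\end{proof}

Denote the three projections by $\pi_u,\pi_0,\pi_s$. For a small $\nu_0>0$ we use the equivalent norm
\eq{\label{adapted}
|\mathbf h|=|\mathsf a(\mathbf h)|+|\mathsf z(\mathbf h)|+\sup_{t\geq0}e^{\nu_0t}\|e^{t\mc A}\pi_s\mathbf h\|_{\mc H}.
}
In this norm $e^{t\mc A}$ is bounded by $e^{\mu t}$ on $\mc H$, by $1$ on $\mc H_0\oplus\mc H_s$, and by $e^{-\nu_0t}$ on $\mc H_s$.

\subsection{Homogeneous solutions}
Consider the metric $-d\sigma^2+e^{2\chi(\sigma)}|dx|^2+e^{2\varphi(\sigma)}\gamma$. Put $V=e^{m\chi+q\varphi}$ and $\theta=V'/V$. Einstein's equations are
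\eq{\label{ode}
\chi''+\theta\chi'=m,\qquad \varphi''+\theta\varphi'=m(1-e^{-2\varphi}),
}
together with the constraint
\eq{\label{constr}
\theta^2-m\chi'^2-q\varphi'^2+qme^{-2\varphi}-m(n-1)=0 .
}
They imply
\eq{\label{ray}
\theta'\leq m-\theta^2/n,\qquad V''=m(n-qe^{-2\varphi})V .
}

\begin{lem}\label{lem:hom}
There are solutions $g^\pm$ with $\varphi\sim\pm e^{\mu\sigma}$ and $\chi'-1=O(e^{\mu\sigma})$ as $\sigma\to-\infty$, with the following properties.
\begin{itemize}
\item[(i)] $g^+$ exists for all $\sigma$, and $\chi',\varphi'\to H=\sqrt{m/n}$ as $\sigma\to\infty$.
\item[(ii)] $g^-$ exists up to a finite time $\sigma_*$. It satisfies $\chi'>0$ and $\liminf_{\sigma\to\sigma_*}V=0$.
\item[(iii)] After a change of time coordinate, $g^\pm=\bar g+u^\pm$ satisfies $\Upsilon=0$, and $u^\pm=O(e^{\mu t})$ with all derivatives as $t\to-\infty$.
\end{itemize}
\end{lem}
\begin{proof}
The equilibrium $(\varphi,\varphi',\chi')=(0,0,1)$ of \eqref{ode} has eigenvalues $\mu$, $-m-\mu$, $-2m$. Let $g^\pm$ be the two branches of its unstable manifold. The left hand side $Z$ of \eqref{constr} satisfies $Z'=-2\theta Z$ and tends to zero as $\sigma\to-\infty$, so it vanishes. By \eqref{ode}, the signs of $\varphi$, $\varphi'$ and $\chi'$ are preserved. By \eqref{ray}, $\theta$ is bounded above. Hence $|\varphi'|'\geq c-C|\varphi'|$ for $\sigma\geq\sigma_0$, with $c>0$, and $|\varphi|\to\infty$ on any branch which exists for all time.

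For $g^+$, the constraint gives $\theta^2\geq m(m-1)$ and bounds $\chi',\varphi'$. So the solution is global and $\theta\geq\sqrt{m(m-1)}$. From $(\chi'-\varphi')'=-\theta(\chi'-\varphi')+me^{-2\varphi}$ we get $\chi'-\varphi'\to0$. Now \eqref{constr} gives (i).

If $g^-$ were global, then eventually $V''\leq-V$ by \eqref{ray}, which is impossible for a positive function. So $\sigma_*<\infty$. Suppose $V$ is bounded below near $\sigma_*$. Then $(V\chi')'=mV$ bounds $\chi'$, hence $\chi$ and $\varphi$, and then \eqref{ode} bounds $\varphi'$. The solution would extend past $\sigma_*$. This proves (ii).

For these metrics the gauge condition reduces to $\Box_gt=-m$. It is solved by $t'=mV^{-1}\int_{-\infty}^\sigma V=1+O(e^{\mu\sigma})$. A constant rescaling of $x$ gives (iii).
\end{proof}

\section{Expanding and collapsing regimes}\label{sec:3}
Fix a slice of $g^+$ and a slice of $g^-$, and a large integer $N_1=N_1(n)$. We say that a maximal vacuum development \emph{contains an $\eps$-copy of $g^\pm$} if it contains an acausal spacelike hypersurface $\{|x|\leq1/\eps\}\times K$ whose data are $\eps$-close in $C^{N_1}$ to those of the chosen slice. By Cauchy stability, as $\eps\to0$ such developments converge to $g^\pm$ on compact sets to the future of the slice. We take $N_1$ so large that the convergence holds in $C^{n+4}$.

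\subsection{Expansion}
We use the vacuum case of Ringstr\"om's local stability theorem.

\begin{thm}[{\cite[Theorem 2]{Ri08}}]\label{thm:ring}
Let $n\geq3$ and $\ric(g)=nH^2g$. There is an $\eps_R>0$ with the following property. Suppose that on a coordinate ball of radius $4/H$ the metric and second fundamental form are $\eps_R$-close in $C^{n+2}$ to $(\delta,H\delta)$. Then all causal geodesics starting in the concentric ball of radius $1/H$ are future complete. All causal curves starting there remain in a chart $[0,\infty)\times B$, $B\subset\R^n$, with the following asymptotics. The lapse tends to one, and the rescaled spatial metric $e^{-2Ht}g$ converges with all spatial derivatives to a Riemannian metric $g_\infty$. The rescaled second fundamental form converges in the same sense to $Hg_\infty$.
\end{thm}

\begin{lem}\label{lem:exp}
If $\eps$ is small and a maximal development contains an $\eps$-copy of $g^+$, then every future inextendible causal curve through $\{|x|\leq3\}\times K$ is asymptotically de Sitter. If it is a geodesic, it is future complete.
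\end{lem}
\begin{proof}
By Lemma \ref{lem:hom}(i), on a sufficiently late slice of $g^+$ every point is the centre of a ball as in Theorem \ref{thm:ring}, with $\eps_R/2$ in place of $\eps_R$. The causal curves in question reach that slice within a fixed compact set. The claim follows from Cauchy stability.
\end{proof}

\subsection{Collapse}
Hawking's theorem needs a global slice, and Penrose's a noncompact one. We have neither, so we argue directly.

\begin{lem}\label{lem:col}
If $\eps$ is small, a maximal development containing an $\eps$-copy of $g^-$ is future causally geodesically incomplete.
\end{lem}
\begin{proof}
Let $\Sigma=\{x=0\}\times K$ in the copy. Join $\Sigma$ by maximizing geodesics to a sequence of points in its future which leaves every compact set. In the limit we get a future inextendible causal geodesic $c(\lambda)=\exp^\perp(\lambda\xi)$, normal to $\Sigma$, which maximizes the distance from $\Sigma$. It has no focal points. Let $g(\xi,\xi)=-\omega^2$ with $\omega\geq0$, and put
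\[
J(\lambda)=\lambda^m\,|\det d\exp^\perp_{\lambda\xi}| .
\]
If $\omega>0$, then $J$ is the transverse volume of the normal congruence. Its expansion $\vartheta=J'/J$ satisfies $\vartheta'\leq m\omega^2-\vartheta^2/n$. If $c$ is complete, this forces $\vartheta\geq-\omega\sqrt{mn}$. If $\omega=0$, then $J/\lambda$ is the area element of the null congruence, which is nondecreasing if $c$ is complete. In both cases completeness implies that
\eq{\label{mono}
e^{\omega\sqrt{mn}\,\lambda}J(\lambda)\quad\text{is nondecreasing.}
}

Suppose the lemma fails for a sequence $\eps\to0$. Normalize the vectors $\xi$ in an auxiliary Riemannian metric and pass to a subsequence. We obtain a causal geodesic of $g^-$, normal to $\{x=0\}\times K$ in the slice $\sigma=\sigma_0$, which satisfies \eqref{mono} for as long as $\sigma<\sigma_*$. Its proper length $\omega\lambda$ is at most $\sigma_*-\sigma_0$. So $J$ stays bounded away from zero as $\sigma\to\sigma_*$.

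We now compute $J$ for $g^-$. Normal geodesics are constant in $K$. They have a conserved momentum $P\in\R^m$, and
\[
w:=\frac{d\sigma}{d\lambda}=\sqrt{\omega^2+|P|^2e^{-2\chi}},\qquad x=PI_1,\qquad I_j=\int_{\sigma_0}^\sigma e^{-2\chi}w^{-j}\,d\sigma .
\]
At fixed $\omega$ and $\sigma$ we find $\det(\p x/\p P)=\omega^2I_1^{m-1}I_3$. For $\omega>0$ the transverse volume is proportional to $Vw\det(\p x/\p P)$. Normalizing by $J\sim\lambda^m$ at $\lambda=0$, we get
\[
J=\big(we^{2m\chi}V^{-1}\big)(\sigma_0)\cdot V\,w\,I_1^{m-1}I_3 .
\]
By continuity this also holds for $\omega=0$. Since $\chi$ increases, $w$ is nonincreasing and $e^\chi w$ is nondecreasing. Hence $I_1$ and $wI_3\leq I_2$ are bounded on $[\sigma_0,\sigma_*)$. So $J\leq CV$, which contradicts Lemma \ref{lem:hom}(ii).
\end{proof}

\section{Nonlinear dynamics}\label{sec:4}

\subsection{Rescaled patches and local existence}
Fix $\beta$ as in \eqref{beta}, and let $\rho_0$ be large. The \emph{patch} with centre $x_0\in\R^m$ is
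\[
\{t\geq0,\ |x-x_0|\leq R(t)\}\times K,\qquad R(t)=\rho_0e^{-\beta t}.
\]
Its physical radius $\rho=e^tR\geq\rho_0$ grows exponentially. In the coordinate $y=(x-x_0)/R$ we have $e_i=\rho^{-1}\p_{y^i}$. Let $H^k$ be the Sobolev space of $\{|y|\leq1\}\times K$, and put
\[
\|u\|_k=\|u\|_{H^k}+\|\p u\|_{H^k}.
\]
For small $u$, causal curves satisfy $|dx/dt|\leq2e^{-t}$. So the lateral boundary of a patch is spacelike, and no boundary condition is needed. The terms containing $\Pi$ are of lower order, local in $(t,x)$ and bounded on all Sobolev spaces of $K$. The usual local theory therefore applies to \eqref{wave}. For large $k$, smooth data have a unique smooth solution, which depends continuously on the data and continues as long as $\|u\|_k$ stays small. Solutions on different patches agree on overlaps. Their union is a globally hyperbolic development, and so it embeds in the maximal one.

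We work at two orders $k\in\{N,N+1\}$. The integer $N$ is so large that $H^{N-1}\subset C^{N_1+4}$, and it is restricted once more in the proof of Lemma \ref{lem:top}. In the next two subsections, $u$ and $u'$ are solutions on the same patch with
\eq{\label{small}
\|u\|_k\leq\delta,\qquad \|u'\|_{k+1}\leq\delta,\qquad v=u-u' ,
}
and constants $C$ are independent of the small numbers $\delta$ and $\rho_0^{-1}$.

\subsection{Energy estimate}
For $|\alpha|+l=k$ and $w=\p_x^\alpha\na^lv$, define
\[
\E_{\alpha,l}=R^{2|\alpha|-m}\int_{\{|x-x_0|\leq R\}\times K}\Big(\big|\dot w+\tfrac m2w\big|^2+G^{IJ}(u)\langle e_Iw,e_Jw\rangle+|w|^2\Big),\qquad \E=\sum_{|\alpha|+l=k}\E_{\alpha,l}.
\]
In the inner product, the components $v_{00},v_{0I}$ carry a small constant weight, chosen below. The norm $\|v\|_k$ is equivalent to $\E^{1/2}+\|v\|_{k-1}$.

\begin{lem}\label{lem:top}
With $\nu_1=m(1-\beta)/4$, we have
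\eq{\label{top}
\tfrac d{dt}\E^{1/2}\leq-\nu_1\E^{1/2}+C\|v\|_{k-1}+C(\delta+\rho^{-1})\|v\|_k .
}
\end{lem}
\begin{proof}
Subtracting the equations \eqref{wave} and using Moser's inequalities, we get
\eq{\label{diff}
\ddot v+m\dot v-G^I(u)e_I\dot v-G^{IJ}(u)e_Ie_Jv=\mc Lv+Q_1,\qquad \|Q_1\|_{H^k}\leq C(\|u\|_k+\|u'\|_{k+1})\|v\|_k .
}
Thus $w$ solves an equation with the same left hand side and some right hand side $f$. Multiply it by $2(\dot w+\frac m2w)$ and integrate by parts. The damping contributes $-m\E_{\alpha,l}$, and the weight $R^{2|\alpha|-m}$ contributes $(m-2|\alpha|)\beta\E_{\alpha,l}$. The boundary term is nonpositive. So is the term coming from $[\p_t,e_i]=-e_i$, up to $C\delta\E_{\alpha,l}$. With $\|\cdot\|$ the $L^2$-norm weighted as in $\E_{\alpha,l}$, we obtain
\[
\tfrac d{dt}\E_{\alpha,l}\leq-\big(m(1-\beta)+2\beta|\alpha|-C\delta\big)\E_{\alpha,l}+\big(C_0\|w\|+2\|f\|\big)\E_{\alpha,l}^{1/2},
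\]
where $C_0$ depends only on $m$.

The term $Q_1$ and the commutators with $G^I$ and $G^{IJ}-\delta^{IJ}$ contribute at most $C\delta\|v\|_k$ to $\|f\|$. Here we use $\|e_I\p v\|_{H^{k-1}}\leq C\|v\|_k$. Commuting covariant derivatives on $K$ contributes $C\|v\|_{k-1}$. The terms (c) of $\mc L$ map the components $v_{ij}$ to the equations for $v_{00},v_{0I}$. We fix the weight of the latter, independently of $k$, so that these terms contribute at most $\frac18m(1-\beta)\E_{\alpha,l}^{1/2}$, up to commutators already counted.

It remains to treat $\|w\|$ and the terms (a) and (b). Let first $l\geq1$. Then $|\alpha|\leq k-1$, so $\|w\|$ and the terms (a) are bounded by $C\|v\|_{k-1}$. The terms (b) are bounded by
\[
C\rho^{-1}\|\p_y\p_y^\alpha\na^lv\|_{L^2}\leq C\rho^{-1}\|\na v\|_{H^k}\leq C\rho^{-1}\|v\|_k .
\]
Now let $l=0$, so that $|\alpha|=k$. Since $\mc L$ commutes with $\p_x$, the terms (a) and (b) are bounded by $C_1\E_{\alpha,0}^{1/2}$ with $C_1$ independent of $k$. We require $2\beta N\geq C_0+2C_1$, so that these terms and $C_0\|w\|$ are absorbed by $-2\beta|\alpha|\E_{\alpha,0}$. Summing over $(\alpha,l)$ gives \eqref{top}.
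\end{proof}

\subsection{Improved decay}
Regard $\bv=(v_{IJ},\dot v_{IJ},v_{00},v_{0I})$ as a function of $y$ with values in $\mc H$. Define
\eq{\alg{
&a=\mathsf a(\bv)|_{y=0},\qquad p=\p_y\mathsf a(\bv)|_{y=0},\qquad z=\mathsf z(\bv)|_{y=0},\\
&r_0=|\pi_s\bv|_{y=0}+\sum_i|(1-\pi_u)\p_{y^i}\bv|_{y=0}+\sup_{|y|\leq1}\sum_{i,j}|\p_{y^i}\p_{y^j}\bv| .
}}
By Taylor's formula, $|a|+|p|+|z|+r_0$ is equivalent to the norm of $\bv$ in $C^2_y\mc H$.

\begin{lem}\label{lem:low}
With $\nu_2=\min(\nu_0,\beta,2\beta-\mu)>0$ and $\mc R=(\|u\|_k+\|u'\|_{k+1}+\rho^{-1})\|v\|_k$, we have
\eq{\label{low}
|\dot a-\mu a|+|\dot p-(\mu-\beta)p|+|\dot z|\leq C\mc R,\qquad \dot r_0\leq-\nu_2r_0+C\mc R .
}
\end{lem}
\begin{proof}
Take the spatial components of \eqref{diff} and the difference of the two gauge conditions. Move all nonlinear terms and all terms containing $e_i=\rho^{-1}\p_{y^i}$ to the right. At each fixed $x$ this gives $\dot\bv=\mc A\bv+F$, and $\|F\|_{C^2_y\mc H}\leq C\mc R$ by Sobolev embedding. The derivative $\p_x$ commutes with $\p_t-\mc A$. Since $\p_y=R\p_x$, each $y$-derivative lowers the growth rate by $\beta$. The supremum in $r_0$ is taken over a shrinking set of points $x$. Now \eqref{low} follows from Lemma \ref{lem:lin} and the bounds after \eqref{adapted}.
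\end{proof}

We combine the two estimates. For a constant $L\geq1$, put $r=r_0+L^{-1}\E^{1/2}$.

\begin{prop}\label{prop}
There is a $\nu>0$ with the following property. For every small $\eta>0$ one can choose $L$, and then $\delta$ and $\rho_0$, such that under \eqref{small} the norm $\|v\|_k$ is equivalent to $|a|+|p|+|z|+r$, and
\eq{\label{system}\alg{
|\dot a-\mu a|+|\dot p-(\mu-\beta)p|+|\dot z|&\leq\eta\,(|a|+|p|+|z|+r),\\
\dot r&\leq-\nu r+\eta\,(|a|+|p|+|z|).
}}
For a single solution, that is for $v=u$, the same inequalities hold without $|z|$ on the right.
\end{prop}
\begin{proof}
Put $X=|a|+|p|+|z|+r_0$. The gauge condition expresses $\dot v_{00},\dot v_{0I}$ through $\bv$, up to errors bounded by $C\mc R$. So $\|v\|_0\leq CX+C(\delta+\rho^{-1})\|v\|_k$. We also have the interpolation inequality $\|v\|_{k-1}\leq\epsilon\|v\|_k+C_\epsilon\|v\|_0$. Taking first $\epsilon$ and then $\delta+\rho_0^{-1}$ small, we deduce from \eqref{top} that
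\[
\|v\|_k\leq C(\E^{1/2}+X),\qquad \tfrac d{dt}\E^{1/2}\leq-\tfrac12\nu_1\E^{1/2}+CX .
\]
Add $L^{-1}$ times the second inequality to the estimate for $\dot r_0$. Choose $L$ with $C/L$ small, and then $\delta,\rho_0$ with $CL(\delta+\rho_0^{-1})$ small. This gives \eqref{system} with $\nu=\min(\nu_1/4,\nu_2/2)$.

For the last claim, fix a time and let $u'=u_z$, where $z$ is the value for $u$ at that time. Subtracting $u_z$ changes neither $a,p,r$ nor $\dot z$, and it makes $z$ vanish at that time. We decrease $\delta$ so that $u_z$ is admissible in \eqref{small}.
\end{proof}

Unless stated otherwise, $r$ refers to the order $k=N$. We put $b=|p|+r$ for a single solution and $b=|p|+|z|+r$ for a difference. In both cases \eqref{system} gives
\eq{\label{ab}
|\dot a-\mu a|\leq\eta(|a|+b),\qquad \dot b\leq(\mu-\beta)b+2\eta(|a|+b).
}

\subsection{Initial data for the patches}
\begin{lem}\label{lem:data}
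There is a $\Theta\geq10$, depending only on $m$, $K$, $N$ and the norms fixed above, with the following property. Let $L,\rho_0\geq1$ and $\eps'>0$. Then there are $t_0,\eps_1>0$, a neighbourhood $\mc U$ of $D_0$ in some $H^{N_0}$, and finitely many charts $\{|x|\leq4\rho_0\}$ of $M$ whose unit balls cover $M$, such that the following holds. For $D\in\mc U$, take as initial slice the Cauchy surface at distance $t_0$ from $D$, in Gaussian coordinates. Then for every chart and every centre $|x_0|\leq3\rho_0$:
\begin{itemize}
\item[(i)] The initial value of $\|u\|_{N+1}$ is at most $\eps'$.
\item[(ii)] Let $D,\tilde D\in\mc U$ and $\varsigma\neq0$ satisfy $\|\varsigma^{-1}(\tilde D-D)-\dot D_0\|_{H^{N_0}}\leq\eps_1$. Then the initial value of $v=\tilde u-u$ satisfies $b\leq\frac12\Theta|a|$, and $a/\varsigma$ lies between two positive constants.
\end{itemize}
\end{lem}
\begin{proof}
Use normal coordinates of $\cosh^2(t_0)g_M$. As $t_0\to\infty$, the data of $g_*$ in these charts converge smoothly to those of $\bar g$ at $t=0$. So (i) follows from Cauchy stability.

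The development of $D_s$ has the form $-dt^2+e^{2\chi}g_M+e^{2\varphi}\gamma$. Let $f=\p_s\varphi$ and $\zeta=\p_s\chi$ at $s=0$. Linearizing the equation for $\varphi$ and the constraint gives
\[
\ddot f+m\tanh(t)\dot f=2mf,\quad f(0)=1,\quad \dot f(0)=0,\qquad
\frac d{dt}\Big(\frac{\zeta}{\tanh t}\Big)=\frac{q\,(f-\tanh(t)\dot f)}{(m-1)\tanh^2t}.
\]
Hence $f>0$, and $\dot f\geq cf$ for $t\geq1$. It follows that $|\zeta|+|\dot\zeta|\leq C(f+\dot f)$ for $t\geq1$. For large $t_0$, the variation of the patch data in the direction $\dot D_0$ therefore has
\[
a=2q\big(\dot f+(m+\mu)f\big)(1+o(1)),\qquad \|v\|_N\leq C(f+\dot f).
\]
Since $b\leq C\|v\|_N$ uniformly in $L\geq1$, this gives $b\leq\frac14\Theta a$ with $\Theta$ independent of $L$, $\rho_0$ and $t_0$.

Finally, the map from $D$ to the data at distance $t_0$ extends to pairs which need not satisfy the constraints, by solving in a fixed wave gauge. For large $N_0$ it is a $C^1$ map from a neighbourhood of $D_0$ in $H^{N_0}$ to $C^{N+4}$. So (ii) follows from the mean value theorem, once $\mc U$ and $\eps_1$ are small.
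\end{proof}

\subsection{Approach and departure}
We now fix the constants. Choose $\eta$ so small that $\eta(1+\Theta)(2+\Theta)\leq\beta/8$, and small enough for Lemma \ref{lem:alt} below. Then choose $L,\delta,\rho_0$ by Proposition \ref{prop}, for both orders $k$. The inequalities \eqref{ab} have the following consequences, for a single solution and for a difference, as long as \eqref{small} holds.
\begin{itemize}
\item[(C1)] For $1\leq\Theta'\leq\Theta$, the cone $\{b\leq\Theta'|a|,\ a\neq0\}$ is forward invariant. In it, $|\dot a/a-\mu|\leq\beta/8$.
\item[(C2)] While $b\geq|a|$, we have $\dot b\leq(\mu-\beta/2)b$.
\end{itemize}
Indeed, where $b=\Theta'|a|$, the derivative of $b-\Theta'|a|$ is at most $(-\beta\Theta'+\beta/8)|a|<0$. The other claims are immediate.

Next choose $\delta_1>0$ so small that $|a|+|z|+b\leq(4+2\Theta)\delta_1$ implies $\|u\|_N\leq\delta/2$. We also require that the solutions $u^\pm$ of Lemma \ref{lem:hom}(iii) satisfy $\|u^\pm\|_{N+1}\leq\delta/2$ until their value of $a$ first reaches $\pm\delta_1$. The slices on which this happens are the ones we use in Section \ref{sec:3}.

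Finally, let $\eps>0$ be much smaller than all previous constants, and put $\eps(t)=\eps e^{-\nu t/2}$. By Lemma \ref{lem:data} we may assume that initially
\[
|a|+|p|+|z|+r\leq\eta\eps
\]
at both orders $k$, for all $D\in\mc U$ and all centres $|x_0|\leq3\rho_0$.

\begin{lem}\label{lem:app}
Suppose that $|a|+|p|\leq3\eps(t)$ for $t\leq t_1$, as long as the solution exists. Then it exists up to $t_1$. At both orders $k$ it satisfies $r\leq C\eta\eps(t)$ and $|z|\leq C\eps$, with $C$ independent of $\eta$.
\end{lem}
\begin{proof}
As long as $\|u\|_k\leq\delta$, integrating \eqref{system} gives $r\leq(1+6/\nu)\eta\eps(t)$ and $|\dot z|\leq C\eta\eps(t)$. For small $\eps$ these bounds imply $\|u\|_k\leq\delta/2$, so the solution continues.
\end{proof}

\begin{defn}
A centre is \emph{critical} if $|a|+|p|<\eps(t)$ for all $t\geq0$. It is of \emph{type $\pm$} if the solution exists with $\|u\|_N<\delta$ up to some time $t'$ at which
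\eq{\label{type}
\pm a>0,\qquad b<\Theta|a|,\qquad |a|+|z|<\sqrt\eps .
}
\end{defn}
Being of type $\pm$ is an open condition on the data and the centre. The next lemma removes the unstable directions $p$.

\begin{lem}\label{lem:alt}
If a centre $|x_0|\leq2\rho_0$ is neither critical nor of type $+$, then some centre $|\tilde x_0|\leq3\rho_0$ is of type $-$.
\end{lem}
\begin{proof}
Let $t_1$ be the first time at which $|a|+|p|=\eps(t_1)$. By Lemma \ref{lem:app}, $r\leq C\eta\eps(t)$ on $[0,t_1]$. If $a\geq\eps(t_1)/3$ at $t_1$, then \eqref{type} holds with the sign $+$. So $a<\eps(t_1)/3$, and therefore $a-|p|\leq-\eps(t_1)/3$ at $t_1$.

Let $\tilde x_0=x_0-R(t_1)\,p(t_1)/|p(t_1)|$, or $\tilde x_0=x_0$ if $p(t_1)=0$. For $t\leq t_1$ this point has a coordinate $y(t)$ with $|y(t)|\leq1$ in the patch of $x_0$. The solutions on the two patches agree on the overlap. By Taylor's formula, the quantities $\tilde a,\tilde p$ of the new centre satisfy
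\[
|\tilde a-a-p\cdot y(t)|+|\tilde p-p|\leq Cr_0\leq C\eta\eps(t),
\]
with $C$ independent of $\eta$. For small $\eta$, Lemma \ref{lem:app} thus applies to $\tilde x_0$. At $t_1$ we obtain $\tilde a\leq-\eps(t_1)/4$, $\tilde b\leq2\eps(t_1)$ and $|\tilde a|+|\tilde z|\leq C\eps$. So $\tilde x_0$ is of type $-$.
\end{proof}

\begin{lem}\label{lem:dep}
Suppose \eqref{type} holds at time $t'$. Then the solution continues up to a first time $T>t'$ at which $a=\pm\delta_1$, and $T-t'\geq c\log(\delta_1/\sqrt\eps)$. There is a solution $u'$, obtained from $u^\pm$ by a translation in $t$ and a linear change of $x$, which has $a'(T)=\pm\delta_1$ and
\eq{\label{shadow}
\|u(T)-u'(T)\|_N\leq Ce^{-\beta(T-t')/4}.
}
Here $c,C>0$ are independent of $\eps$.
\end{lem}
\begin{proof}
By (C1) the cone persists and $|a|$ grows at a rate within $\beta/8$ of $\mu$. Also $|\dot z|\leq\eta(1+\Theta)|a|$ gives $|z|\leq\sqrt\eps+|a|$. By the choice of $\delta_1$, the solution continues until $|a|=\delta_1$, and the bound on $T-t'$ follows.

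Choose $u'$ with $a'(T)=\pm\delta_1$ and $u'\to u_{z(t')}$ as $t\to-\infty$. We write $a_v,b_v$ for the quantities of $v=u-u'$. At time $t'$ we have
\[
b_v\leq C\big(|a(t')|+e^{-\mu(T-t')}\big)\leq Ce^{-(\mu-\beta/8)(T-t')} .
\]
Since $a_v(T)=0$, (C1) shows that $b_v\geq|a_v|$ throughout $[t',T]$. Now (C2) gives \eqref{shadow}.
\end{proof}

Pass to the physical coordinate $e^T(x-x_0)$ and undo the linear change of $x$. Since $\rho(T)\geq e^{(1-\beta)(T-t')}$, Lemma \ref{lem:dep} shows that the slice $t=T$ contains an arbitrarily good copy of $g^\pm$ when $\eps$ is small. We fix $\eps$ so that Lemmas \ref{lem:exp} and \ref{lem:col} apply to it.

\begin{lem}\label{lem:crit}
At a critical centre there is a $z_\infty$ with $\|u-u_{z_\infty}\|_{N+1}\leq C\eps(t)$. A causal geodesic which stays in the patch for all $t\geq0$ is future complete.
\end{lem}
\begin{proof}
The first claim follows from Lemma \ref{lem:app} and $|\dot z|\leq C\eps(t)$. For the metric $\bar g+u_{z_\infty}$, the Christoffel symbols $\Gamma^0$ form a nonnegative quadratic form. So $w=dt/d\lambda$ satisfies $\frac d{dt}\log w\leq C\eps(t)$ along a causal geodesic of $g$. Hence $w$ is bounded and the affine parameter $\lambda$ is unbounded.
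\end{proof}

\begin{lem}\label{lem:comp}
Let $D,\tilde D,\varsigma$ be as in Lemma \ref{lem:data}(ii), and let $x_0$ be critical for $D$. Then for $\tilde D$ the centre $x_0$ is of type $+$ if $\varsigma>0$ and of type $-$ if $\varsigma<0$. Its time $T$ in Lemma \ref{lem:dep} satisfies
\[
T=\mu^{-1}\log|\varsigma|^{-1}+O(1).
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:crit}, the solution $u$ for $D$ is small at order $N+1$. So Proposition \ref{prop} applies to $v=\tilde u-u$ at order $N$. By (C1) we have $b_v\leq\frac12\Theta|a_v|$ for as long as $\|\tilde u\|_N\leq\delta$. Moreover $a_v$ has the sign of $\varsigma$ and grows exponentially. When $|a_v|=\eps^{3/4}$, we have $\tilde a=a_v+O(\eps)$, $\tilde b\leq b_v+O(\eps)$ and $\tilde z=O(\eps^{3/4})$. So \eqref{type} holds for $\tilde u$.

To find $T$, apply the first estimate of Lemma \ref{lem:low} after the linear change of $x$ which takes $u_{z_\infty}$ to $0$. This change preserves the equations and the quantity $a_v$. We obtain
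\[
|\dot a_v/a_v-\mu|\leq C\big(\eps(t)+|a_v|+\rho^{-1}\big)\qquad\text{on }[0,T].
\]
The integral of the right hand side is bounded independently of $\varsigma$. Since $|a_v(0)|$ is comparable to $|\varsigma|$ and $|a_v(T)|=\delta_1+O(\eps)$, the claim follows.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{main1}]
Let $D\in\mc U$. If some centre $|x_0|\leq3\rho_0$ in some chart is of type $-$, then $D\in\mc C$ by Lemmas \ref{lem:dep} and \ref{lem:col}.

Suppose there is no such centre. By Lemma \ref{lem:alt}, every centre $|x_0|\leq2\rho_0$ is critical or of type $+$. Put $T(x_0)=\infty$ in the first case, and let $T(x_0)$ be the time of Lemma \ref{lem:dep} in the second. In each chart, let $\mc P$ be the union of the patches of these centres, each taken up to the time $T(x_0)$.

An inextendible causal curve $c$ crosses the initial slice of the patches in the unit ball of some chart. Let $(0,t^*)$ be the maximal interval during which it stays in the interior of $\mc P$. Since $|dx/dt|\leq2e^{-t}$, the limit $x^*=\lim_{t\to t^*}x(t)$ exists, $|x^*|\leq3$, and
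\eq{\label{follow}
|x(t)-x^*|\leq2e^{-t}\qquad\text{for }t<t^*.
}
If $t^*<T(x^*)$, then $c$ would converge to an interior point of the patch of $x^*$, contrary to the choice of $t^*$. So \eqref{follow} holds for all $t<T(x^*)$.

If $x^*$ is of type $+$, then $c$ passes through the centre region of a copy of $g^+$. By Lemma \ref{lem:exp} it is asymptotically de Sitter, and future complete if it is a geodesic. If $x^*$ is critical, then by Lemma \ref{lem:crit} the curve is asymptotically critical, after a linear change of $x$, and again future complete if it is a geodesic.

Thus $D\in\mc E$ if all centres $|x_0|\leq2\rho_0$ are of type $+$. Otherwise there is a critical centre, whose world lines are asymptotically critical, and $D\in\mc T$. The three sets are disjoint by definition. Hence $\mc C$ is characterized by the existence of a centre of type $-$, and $\mc E$ by all centres $|x_0|\leq2\rho_0$ being of type $+$. Both conditions are open, the second by compactness.
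\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Every $D\in\mc T$ has a critical centre. By Lemma \ref{lem:comp},
\eq{\label{cone}
D\in\mc T,\quad \varsigma<0,\quad \|\varsigma^{-1}(\tilde D-D)-\dot D_0\|_{H^{N_0}}\leq\eps_1\quad\Longrightarrow\quad\tilde D\in\mc C
}
for all $\tilde D\in\mc U$. Let $\ell$ be a continuous linear functional with $\ell(\dot D_0)=1$, and let $Y$ be the difference of two points of $\mc T$. Applying \eqref{cone} to the two points in the appropriate order gives
\[
\eps_1|\ell(Y)|\leq\|Y-\ell(Y)\dot D_0\|_{H^{N_0}} .
\]
So $\mc T$ lies in a Lipschitz graph over $\ker\ell$.

Choose $s_0$ and then $\eps_0$ so small that every family satisfying \eqref{close} lies in $\mc U$, and that all its difference quotients, as well as $\pm s_0^{-1}(D(\pm s_0)-D_0)$, are within $\eps_1$ of $\dot D_0$. The solution $g_*$ is complete and has no asymptotically de Sitter curves. So $D_0$ has no centres of type $\pm$, and by Lemma \ref{lem:alt} all its centres $|x_0|\leq2\rho_0$ are critical. By Lemma \ref{lem:comp}, $D(s_0)\in\mc E$ and $D(-s_0)\in\mc C$.

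As $\mc E$ and $\mc C$ are open and disjoint, there is an $s^*$ with $D(s^*)\in\mc T$. It is unique by \eqref{cone}. By connectedness, $D(s)\in\mc C$ for $s<s^*$ and $D(s)\in\mc E$ for $s>s^*$.

Finally, let $x_0$ be a critical centre of $D(s^*)$, and apply Lemma \ref{lem:comp} with $\varsigma=s-s^*$. In the development of $D(s)$, consider a curve with $x=x_0$ and constant position in $K$, for $0\leq t\leq T$. Extend it to the past by a normal geodesic of length $t_0$. Along it we have $|u_{00}|\leq C(\eps(t)+|a_v|)$, which is uniformly integrable. So its length is $T+O(1)$, which is \eqref{scaling}. For each sufficiently large fixed $l$, condition \eqref{type} holds at $t'=T-l$ once $s$ is close to $s^*$. This follows as in the proof of Lemma \ref{lem:comp}, because $u-u_{z_\infty}$ tends to zero at that time while $|a_v|$ stays bounded below. By \eqref{shadow}, the data on the slice $t=T$ are then within $Ce^{-\beta l/4}$ of those of $g^\pm$, on a ball of physical radius comparable to $\rho(T)\to\infty$. Letting $l\to\infty$ completes the proof.
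\end{proof}

\end{document}
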